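\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[authoryear]{natbib}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\fc}{fc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\sfc}{\fc_{\oplus}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Size versus accuracy for formulations of the maximum stable set
problem on random graphs and Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

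\begin{document}
\maketitle

\begin{abstract}
We determine how large a linear program (LP) or semidefinite program (SDP)
must be to approximate the maximum weight stable set problem on a random
graph, when the program may depend on the graph but not on the weights.
For $G(n,p)$ with $C/n\le p\le 1/2$ and $\ell=\ln(np)$, with high
probability the smallest relaxation with integrality gap $\rho$ has size
\[
  \exp\Theta\Bigl(\ln n+\frac{\ell^2}{p\rho^2}\Bigr)
  \qquad\text{for all } 1\le\rho\le \frac{c\,\ell}{\ln \ell},
\]
both for LPs and for SDPs. In particular, the best gap of a polynomial size
relaxation on $G(n,1/2)$ is $\Theta(\sqrt{\log n})$. For sparse graphs the
range of $\rho$ is optimal: at gap $\Theta(\ell/\ln\ell)$ the size drops to
linear. The upper bound is an explicit LP based on hashing. The lower bound
is witnessed by almost every random induced subgraph of a suitable density.
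Finally, we show that the hardness does not need randomness. For
\emph{every} graph without a clique or stable set of size $C\log n$, every
LP or SDP with constant gap has size $n^{\Omega(\log n)}$, which is tight.
\end{abstract}

\section{Introduction}

Extended formulations measure the difficulty of an optimization problem by
the size of the smallest convex program that expresses it. Lower bounds in
this model, which goes back to \citet{Yan}, need no complexity assumption.
Strong bounds are known for LPs \citep{FMPTW,Rot,GJW} and for SDPs
\citep{LRS}. Recently \citet{OAI} obtained an exponential SDP bound for
matching, and \citet{KL} a nearly exponential one for approximating
constraint satisfaction problems.\footnote{Exponential bounds are also the
subject of the preprint arXiv:2612.35578, \emph{Exponential lower bounds for
linear and semidefinite formulations and their approximations via bounded
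independence}, whose full text we have not seen. We claim no priority for
worst-case bounds.}

For the maximum stable set problem, the strongest version of the model is
the \emph{non-uniform} one, in which the program is designed for one graph
and only the vertex weights vary. Such programs can do more than NP-hardness
would suggest. Building on \citet{FJ}, \citet{BFPS} observed that every graph
has a linear size LP with gap $O(\sqrt n)$. They also constructed graphs on
which no polynomial size LP has constant gap.

\citet{BFP} asked whether hardness in this model is typical. For the exact
problem on $G(n,p)$ they proved superpolynomial LP lower bounds when
$\log^{6+\varepsilon}n/n\le p=o(1/\log n)$, and the upper bound
$2^{O(\log^2 n/p)}$. They left a gap in the exponent, at best roughly
quadratic, and obtained no superpolynomial bound for constant $p$. Their
proof embeds a prescribed hard graph. This cannot work for $G(n,1/2)$, where
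the embedded graph has $O(\log n)$ vertices and hence a polynomial size
formulation.

In this paper we determine the size needed for a given integrality gap on
$G(n,p)$, up to a constant factor in the exponent. We then show that a single
deterministic property of $G(n,1/2)$, the absence of large cliques and stable
sets, already forces hardness.

\subsection{Contribution}

All lower bounds below hold for SDPs and use only $0/1$ weights. All upper
bounds are LPs and hold for all nonnegative weights.

\paragraph{Random graphs}
Main Theorem~\ref{main:random} is the trade-off stated in the abstract. On
$G(n,1/2)$ the best gap at size $N\ge n^6$ is
\[
  \Theta\Bigl(1+\frac{\log n}{\sqrt{\log N}}\Bigr).
\]
The square root comes from a new LP. Listing the stable sets of size $t$ gives
gap $O(\log n/t)$ at size $n^{t}$. We list only their images under hash
functions, and get the same gap at size $n^{O(1)}2^{O(t^2)}$. No SDP does
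better.

On $G(n,D/n)$ with $D$ a large constant there is an abrupt transition. Gap
$\rho\le c\ln D/\ln\ln D$ needs size $\exp\Theta(n\ln^2D/(D\rho^2))$, whereas
$2n+1$ inequalities give gap $O(\ln D/\ln\ln D)$. The special case $\rho=1$
of the trade-off closes the gap left by \citet{BFP}.

\paragraph{Ramsey graphs}
An $n$-vertex graph is \emph{$C$-Ramsey} if it has no clique and no stable
set with more than $C\ln n$ vertices. Main Theorem~\ref{main:ramsey} states
that on every such graph, every constant gap needs size $n^{\Theta(\log n)}$.
So listing all stable sets is optimal up to the constant in the exponent.

\paragraph{Method}
A random set is called spread if it is unlikely to contain any given set. A
family that carries a spread distribution has a member inside a sparse random
set \citep{FKNP}. We show that a small SDP behaves as if this conclusion held
whenever the hypothesis holds for \emph{small} sets
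(Theorem~\ref{thm:spread}). Large stable sets can be spread in this local
sense although sparse random sets contain none of them.

As in \citet{LRS}, we approximate a factorization by a sum of low degree
squares. The functional that we test against is a form of pseudo-calibration
\citep{BHKKMP}. Factoring a matrix function only after averaging it is an
idea of \citet{KL} and \citet{OAI}. From the latter we also take the idea of
treating one block at a time while tracking a norm of a weighted Gram matrix.
Our setting needs a factor that depends only locally on the stable set, and a
loss per block close to one. We obtain both by working in a Schatten norm
close to the trace norm. Hash functions were used earlier in extended
formulations by \citet{KPT}.

\subsection{Outline}

Section~\ref{sec:prelim} fixes the model and lists the tools.
Section~\ref{sec:spread} proves the general lower bound. We treat random
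graphs in Section~\ref{sec:random} and Ramsey graphs in
Section~\ref{sec:ramsey}. Section~\ref{sec:conclusion} states a conjecture
and the cases left open.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be a graph on $n$ vertices. We write $\chi^S$ for the indicator
vector of $S\subseteq V$, and $\STAB(G)$ for the convex hull of the indicator
vectors of stable sets. The maximum size of a stable set is $\alpha(G)$, and
its maximum weight under $w\ge0$ is $\alpha_w(G)$. We put
$x(W)=\sum_{v\in W}x_v$. A graph is \emph{$\Delta$-degenerate} if its
vertices can be ordered so that each has at most $\Delta$ earlier neighbors.
We do not optimize constants.

\subsection{Linear and semidefinite formulations}

\begin{defn}[Formulation complexity]
A convex set $Q\subseteq[0,1]^V$ has an \emph{SDP formulation of size $N$} if
it is an affine image of $\{z: L(z)\succeq0\}$, where $L$ is an affine map
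from an affine space to the symmetric $N\times N$ matrices. If $L$ is
diagonal, this is an \emph{LP formulation}. We call $Q$ a \emph{relaxation}
if $\STAB(G)\subseteq Q$. Its \emph{gap} is the least $\rho$ such that
$\langle w,x\rangle\le\rho\,\alpha_w(G)$ for all $x\in Q$ and $w\ge 0$. Let
$\fc(G,\rho)$ and $\sfc(G,\rho)$ be the least size of an LP and of an SDP
formulation of a relaxation with gap at most $\rho$.
\end{defn}

Write $\val_Q(W)=\sup_{x\in Q}x(W)$. Since $Q$ is bounded, the image of $z$
is an affine function of $L(z)$. Comparing dimensions gives
\begin{equation}\label{eq:trivial}
  \sqrt n\le\sfc(G,\rho)\le\fc(G,\rho)\le\#\{\text{stable sets of }G\}.
\end{equation}

\begin{rem}
In the non-uniform model of \citet{BFP} the objectives are the induced
subgraphs of $G$, that is, the $0/1$ weights, and the constraints
$0\le x\le1$ are not required. Our bounds apply to that model up to an
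additive $2n$.
\end{rem}

\subsection{Size lower bounds from factorizations}

We write $\|\cdot\|_s$ for the Schatten $s$-norm, so that $\|\cdot\|_2$ is
the Frobenius norm, and $\|\cdot\|$ for the operator norm. The next statement
combines the factorization theorem \citep{GPT,FMPTW} with the rescaling of
\citet{BDP}; see \citet[Corollary~6.8]{FGPRT}.

\begin{thm}\label{thm:factor}
Let $Q$ have an SDP formulation of size $N$, let $r=N+1$, and let $\tau>0$.
There are positive semidefinite $r\times r$ matrices $A(W)$, for all $W$ with
$\val_Q(W)\le\tau$, and $R(S)$, for all $S$ with $\chi^S\in Q$, such that
\[
  \tr\bigl(A(W)R(S)\bigr)=\tau-|S\cap W|,\qquad
  \|A(W)\|\le r\tau,\qquad \|R(S)\|\le1 .
\]
\end{thm}

\subsection{Two matrix inequalities}

For positive semidefinite $Y,Z$ and $s\ge1$, an inequality of \citet{Ando}
gives
\begin{equation}\label{eq:ando}
  \bigl\|(Y^{1/2}-Z^{1/2})^2\bigr\|_s\le\|Y-Z\|_s .
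\end{equation}
For $\beta\ge2$ and any matrices $Y,Z$, \citet{BCL} proved
\[
 \Bigl(\tfrac12\|Y+Z\|_\beta^\beta+\tfrac12\|Y-Z\|_\beta^\beta\Bigr)^{2/\beta}
 \le\|Y\|_\beta^2+(\beta-1)\|Z\|_\beta^2 .
\]
By induction and the triangle inequality in $L_{\beta/2}$, it follows that
for independent uniform signs $\varepsilon_j$,
\begin{equation}\label{eq:type}
  \Bigl(\E\Bigl\|\sum_{j=1}^m\varepsilon_jH_j\Bigr\|_\beta^\beta\Bigr)^{1/\beta}
  \le\sqrt{\beta m}\qquad\text{whenever all }\|H_j\|_\beta\le1 .
\end{equation}

\section{Lower bounds from locally spread distributions}\label{sec:spread}

Fix disjoint \emph{blocks} $V_1,\dots,V_k\subseteq V$ of sizes
$M_1,\dots,M_k$. A \emph{transversal} is a subset of their union with at most
one element in each block. For $J\subseteq[k]$, let $\cT_J$ be the set of
transversals meeting exactly the blocks in $J$, and let
$M_J=|\cT_J|=\prod_{i\in J}M_i$. For $b\le\min_iM_i$, let $W_b$ contain each
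$v\in V_i$ independently with probability $b/M_i$.

\begin{defn}
A random transversal $S$ is \emph{$(d,\Lambda)$-spread} if $\E|S|\ge k/2$ and
\[
  q_J:=\sum_{T\in\cT_J}\PP[T\subseteq S]^2\le\frac{\Lambda^d}{M_J}
  \qquad\text{for all }|J|\le d .
\]
\end{defn}

Thus $q_J$ is the probability that two independent copies of $S$ have a
common element in each block of $J$.

\begin{thm}\label{thm:spread}
Let $\Lambda\ge200$, let $d$ be even with $2\le d\le k\le\Lambda d$, and let
$\Lambda^{100}\le M_i\le e^\Lambda$ for all $i$. Suppose that
$Q\subseteq[0,1]^V$ contains $\chi^S$ for every value $S$ of a
$(d,\Lambda)$-spread transversal, and has an SDP formulation of size
$N<\Lambda^d-1$. Then
\[
  \PP\bigl[\val_Q(W_{\Lambda^{100}})\le k/8\bigr]\le\Lambda^{-d}.
\]
\end{thm}

\subsection{Smooth square roots}

We first show that adding a random element to a random set has little effect
on the mean of a matrix function. Let $\beta'=\beta/(\beta-1)$.

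\begin{lem}\label{lem:block}
Let $2\le\beta\le b\le M$, and let $X$ contain each element of $[M]$
independently with probability $b/M$. For a function $Z$ from subsets of
$[M]$ to symmetric matrices, put $Z_0=\E Z(X)$ and $Z_v=\E Z(X\cup\{v\})$.
Then
\[
  \frac1M\sum_{v=1}^M\|Z_v-Z_0\|_{\beta'}
  \le3\sqrt{\beta/b}\;\bigl(\E\|Z(X)\|_{\beta'}^{\beta'}\bigr)^{1/\beta'} .
\]
\end{lem}

\begin{proof}
Choose $H_v$ with $\|H_v\|_\beta\le1$ and
$\tr H_v(Z_v-Z_0)=\|Z_v-Z_0\|_{\beta'}$. Let $\xi_v$ be the indicator of
$v\in X$. Since $Z_v=(M/b)\E[\xi_vZ(X)]$, the left side equals
\[
  \frac1b\,\E\tr\bigl(Z(X)H\bigr),\qquad H=\sum_v(\xi_v-\E\xi_v)H_v .
\]
By symmetrization and \eqref{eq:type},
$(\E\|H\|_\beta^\beta)^{1/\beta}\le2\sqrt\beta\,(\E|X|^{\beta/2})^{1/\beta}$.
For $a=\beta/2$, the inequality $y^a\le e^{a(y-1)}$ gives
\[
  \E\bigl(|X|/2b\bigr)^a\le\exp\bigl(-a+b(e^{a/2b}-1)\bigr)\le1 .
\]
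Hence $(\E\|H\|_\beta^\beta)^{1/\beta}\le\sqrt{8\beta b}$, and H\"older's
inequality finishes the proof.
\end{proof}

The next lemma is the core of the lower bound.

\begin{lem}\label{lem:root}
Let $2\le\beta\le b\le M_i\le e^\beta$ for all $i$, and let $\lambda>0$. Let
$A$ map subsets of $\bigcup_iV_i$ to positive semidefinite $r\times r$
matrices. Then there are matrices $C_T$ of a common size, one for each
transversal $T$, such that $B(S)=\sum_{T\subseteq S}C_T$ satisfies
\begin{equation}\label{eq:root}
  B(S)^\top B(S)=\E A(W_b\cup S)\qquad\text{for every transversal }S,
\end{equation}
and such that for every $J\subseteq[k]$,
\begin{equation}\label{eq:decay}
  \frac1{M_J}\sum_{T\in\cT_J}\|C_T\|_2^2
  \le r\max_W\|A(W)\|\cdot(e/\lambda)^{|J|}
  \exp\bigl(3\lambda k\sqrt{\beta/b}\bigr).
\end{equation}
\end{lem}

\begin{proof}
Put $\eta=3\sqrt{\beta/b}$, and $m_T=\lambda^{|J|}/M_J$ for $T\in\cT_J$. We
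construct the $C_T$ by induction on $k$, so that \eqref{eq:root} holds and
\begin{equation}\label{eq:potential}
  \Bigl\|\sum_Tm_TC_TC_T^\top\Bigr\|_{\beta'}
  \le(1+\lambda\eta)^k\bigl(\E\|A(W_b)\|_{\beta'}^{\beta'}\bigr)^{1/\beta'} .
\end{equation}
For $k=0$ take $C_\emptyset=A(\emptyset)^{1/2}$.

For the inductive step write $W_b=W'\cup X$ with $X=W_b\cap V_k$, and let
$S,T$ range over the transversals of the first $k-1$ blocks. For each fixed
$X$, the hypothesis applied to $A(\,\cdot\cup X)$ gives matrices $C_T(X)$.
Let $U(X)$ be the horizontal concatenation of the matrices
$\sqrt{m_T}\,C_T(X)$, and put $Z(X)=U(X)^\top U(X)$. The matrices $U^\top U$
and $UU^\top$ have the same nonzero eigenvalues, so
\begin{equation}\label{eq:previous}
  \bigl(\E\|Z(X)\|_{\beta'}^{\beta'}\bigr)^{1/\beta'}
  \le(1+\lambda\eta)^{k-1}\bigl(\E\|A(W_b)\|_{\beta'}^{\beta'}\bigr)^{1/\beta'} .
\end{equation}

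Let $D_T$ be the block column with $m_T^{-1/2}I_r$ in position $T$ and zeros
elsewhere, and put $D(S)=\sum_{T\subseteq S}D_T$. Then $U(X)D_T=C_T(X)$, so
\begin{equation}\label{eq:compress}
  D(S)^\top Z(X)D(S)=\E_{W'}A(W'\cup S\cup X).
\end{equation}
With $Z_0$ and $Z_v$ as in Lemma~\ref{lem:block}, define
\[
  C_T=Z_0^{1/2}D_T,\qquad
  C_{T\cup\{v\}}=\bigl(Z_v^{1/2}-Z_0^{1/2}\bigr)D_T\quad(v\in V_k).
\]
Then $B(S)=Z_0^{1/2}D(S)$ and $B(S\cup\{v\})=Z_v^{1/2}D(S)$. Averaging
\eqref{eq:compress} proves \eqref{eq:root}. Since $\sum_Tm_TD_TD_T^\top=I$,
the matrix on the left of \eqref{eq:potential} is now
\[
  Z_0+\frac{\lambda}{M_k}\sum_{v\in V_k}\bigl(Z_v^{1/2}-Z_0^{1/2}\bigr)^2 .
\]
By \eqref{eq:ando} and Lemma~\ref{lem:block}, its $\beta'$-norm is at most
$1+\lambda\eta$ times the left side of \eqref{eq:previous}. This completes
the induction.

Finally, $\sum_{T\in\cT_J}m_TC_TC_T^\top$ has rank at most $rM_J$ and is
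dominated by the full sum in \eqref{eq:potential}. By H\"older's inequality,
its trace is at most
\[
 (rM_J)^{1/\beta}\,e^{\lambda\eta k}\,r^{1/\beta'}\max_W\|A(W)\| .
\]
As $M_J^{1/\beta}\le e^{|J|}$, this is \eqref{eq:decay}.
\end{proof}

\subsection{Proof of the general lower bound}

The following lemma turns a small success probability into an overwhelming
one at a lower density. Its proof uses the induction method of \citet{Tal}.

\begin{lem}\label{lem:downset}
Let $\cD$ be a nonempty family of subsets of a finite set, closed under
taking subsets, and let $\dist(W)=\min_{D\in\cD}|W\setminus D|$. Let
$\kappa\ge1$. Let $W$ and $W^+$ contain each element $v$ independently with
probability $\sigma_v$ and $\kappa\sigma_v\le1$, respectively. Then
$\PP[W^+\in\cD]\cdot\E\kappa^{\dist(W)}\le1$.
\end{lem}

\begin{proof}
We use induction on the ground set, the empty case being trivial. Fix $v$.
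Let $\cD_0=\{D\in\cD:v\notin D\}$ and
$\cD_1=\{D\setminus\{v\}:v\in D\in\cD\}\subseteq\cD_0$, and let
$a_j=\PP[W^+\setminus\{v\}\in\cD_j]$. We may assume $a_0>0$. Put
$z=\max(a_1/a_0,1/\kappa)\le1$. If $v\in W$, we can either delete $v$ and use
$\cD_0$, or keep $v$ and use $\cD_1$. Hence
\[
  \E\kappa^{\dist(W)}\le\frac{1-\sigma_v+\sigma_v/z}{a_0},\qquad
  \PP[W^+\in\cD]\le a_0\bigl(1-\kappa\sigma_v(1-z)\bigr).
\]
The product is at most $\exp(\sigma_v(1-z)(1/z-\kappa))\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Suppose that the conclusion fails. Put $b=\Lambda^{40}$, $\tau=k/4$ and
$r=N+1$, and call $W$ \emph{bad} if $\val_Q(W)>\tau$. As
$Q\subseteq[0,1]^V$, the family $\cD=\{W:\val_Q(W)\le k/8\}$ is closed under
taking subsets, and bad sets have $\dist(W)>k/8$. Lemma~\ref{lem:downset}
with $\kappa=\Lambda^{60}$ gives
\begin{equation}\label{eq:bad}
  \PP[W_b\text{ is bad}]\le\Lambda^{d-60k/8}\le\Lambda^{-6d}.
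\end{equation}

Take the factors from Theorem~\ref{thm:factor}, and set $A(W)=0$ for bad $W$.
For a value $S$ of the spread transversal and $J\subseteq[k]$, let $S_J$ be
the part of $S$ in the blocks of $J$. Define
\[
  f_S(J)=\E_{W_b}\bigl[\tau-|S\cap(W_b\cup S_J)|\bigr],\qquad
  g_S(J)=\E_{W_b}\tr\bigl(A(W_b\cup S_J)R(S)\bigr).
\]

\emph{The functional.} For a function $f$ on subsets of $[k]$, let
$\bar f(j)$ be its mean over the sets of size $j$, and put
\[
  \Phi f=\sum_{j=0}^d\gamma_j\bar f(j),\qquad
  \gamma_j=\prod_{0\le i\le d,\ i\ne j}\frac{k-i}{j-i}.
\]
If $f$ is a polynomial of degree at most $d$ in $\chi^J$, then $\bar f$ is a
polynomial of degree at most $d$ in $j$. In that case $\Phi f=f([k])$ by
Lagrange interpolation. Moreover,
\begin{equation}\label{eq:gamma}
  \sum_j|\gamma_j|\le\frac{(2k)^d}{d!}\le(2e\Lambda)^d .
\end{equation}
We estimate $\E_S\Phi g_S$ from both sides.

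\emph{Upper estimate.} The function $f_S$ is affine in $\chi^J$, so
$\E_S\Phi f_S=\tau-\E|S|\le-k/4$. Also
$|g_S(J)-f_S(J)|\le k\,\PP_{W_b}[W_b\cup S_J\text{ is bad}]$.

Let $|J|\le d$, and let $S'$ be an independent copy of $S$. Averaged over
$S$, the law of $W_b\cup S_J$ has a density with respect to the law of $W_b$.
The second moment of this density is
\[
  \E_{S,S'}\prod_{i\in J:\ S\cap S'\cap V_i\ne\emptyset}\frac{M_i}{b}
  \le\sum_{I\subseteq J}M_Iq_I\le(2\Lambda)^d .
\]
By Cauchy--Schwarz and \eqref{eq:bad}, the set $W_b\cup S_J$ is bad with
probability at most $(2\Lambda^{-5})^{d/2}$. With \eqref{eq:gamma} we get
\begin{equation}\label{eq:upper}
  \E_S\Phi g_S\le-\frac k4+k\bigl(8\Lambda^{-3/2}\bigr)^d\le-\frac k8 .
\end{equation}

\emph{Lower estimate.} Apply Lemma~\ref{lem:root} with $\beta=\Lambda$ and
$\lambda=\Lambda^{18}$. Then $3\lambda k\sqrt{\beta/b}\le d$ and
$g_S(J)=\|B(S_J)R(S)^{1/2}\|_2^2$. Consider the truncation
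\[
  \tilde g_S(J)=\Bigl\|\sum_{T\subseteq S_J,\ |T|\le d/2}C_TR(S)^{1/2}\Bigr\|_2^2 .
\]
It has degree at most $d$ in $\chi^J$, so
$\Phi\tilde g_S=\tilde g_S([k])\ge0$.

Put $a=r\sqrt\tau$. By \eqref{eq:root}, $\|B(T)\|_2\le a$ for every
transversal $T$. Inclusion--exclusion gives $\|C_T\|_2\le2^{|T|}a$. So for
$|J|\le d$ both $g_S(J)$ and $\tilde g_S(J)$ are at most $(3^da)^2$, and
\[
  |g_S(J)-\tilde g_S(J)|\le2\cdot3^da\sum_{T\subseteq S_J,\ |T|>d/2}\|C_T\|_2 .
\]
For $I\subseteq J$ with $|I|>d/2$, Cauchy--Schwarz and \eqref{eq:decay} give
\[
  \sum_{T\in\cT_I}\PP[T\subseteq S]\,\|C_T\|_2
  \le\bigl(q_IM_I\,a^2(e/\lambda)^{d/2}e^d\bigr)^{1/2}
  \le a\,e^{3d/4}\Lambda^{-4d}.
\]
There are at most $2^d$ such sets $I$. Using \eqref{eq:gamma} and
$12e^{7/4}<70$, we obtain
\[
  \E_S\Phi g_S\ge-2a^2\bigl(70\Lambda^{-3}\bigr)^d
  =-\frac k2\,r^2\bigl(70\Lambda^{-3}\bigr)^d .
\]
Comparison with \eqref{eq:upper} yields
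$r^2\ge\frac14(\Lambda^3/70)^d\ge\Lambda^{2d}$. This contradicts
$N<\Lambda^d-1$.
\end{proof}

\section{Average case complexity of approximate formulations}\label{sec:random}

In this section $G=G(n,p)$, where $C/n\le p\le1/2$ for a sufficiently large
absolute constant $C$. Thus $\ell=\ln(np)$ is large. Since
$\ell+\ln(1/p)=\ln n$, we have $\ell/p\ge\ln n$ and $(\ln\ell)/p\to\infty$.

\begin{mainthm}[Size versus gap for $G(n,p)$]\label{main:random}
There is an absolute constant $c>0$ such that with high probability (w.h.p.),
simultaneously for all $1\le\rho\le c\,\ell/\ln\ell$, both $\ln\fc(G,\rho)$
and $\ln\sfc(G,\rho)$ are
\[
  \Theta\Bigl(\ln n+\frac{\ell^2}{p\rho^2}\Bigr).
\]
The implied constants are absolute.
\end{mainthm}

Outside a window of values of $p$, we obtain the best gap at every size from
$n^6$ upwards.

\begin{cor}\label{cor:gap}
Let $p\le e^{-\sqrt{\ln n}}$ or $p\ge(\ln\ln n)^3/\ln n$. W.h.p., for all
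$N\ge n^6$, the least gap of an LP relaxation of size at most $N$, and that
of an SDP relaxation of size at most $N$, are both
\[
  \Theta\Bigl(1+\frac{\ell}{\sqrt{p\ln N}+\ln\ell}\Bigr).
\]
\end{cor}

We prove a lower bound and two upper bounds, and combine them at the end of
the section.

\subsection{High formulation complexity for almost all objectives}

\begin{thm}\label{thm:lower}
W.h.p.\ $G$ has the following property for every integer $\theta$ with
$6\ln\ell\le\theta\le\ell/200$. Let $W$ contain each vertex independently
with probability $e^{101\theta}/(np)$. Let $Q$ be any relaxation with an SDP
formulation of size less than $e^{\theta^2/(4p)}-1$. Then with probability at
least $1-2e^{-\theta^2/(4p)}$ over $W$,
\[
  \alpha(G[W])<\frac{210\,\theta}{p}\qquad\text{and}\qquad
  \val_Q(W)>\frac{\ell}{40p}.
\]
In particular, the gap of $Q$ exceeds $\ell/(8400\,\theta)$.
\end{thm}

\begin{proof}
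Fix $k=\lfloor\ell/(4p)\rfloor\ge\ell/(5p)$ blocks of size
$M=\lfloor n/k\rfloor$. Then $np/\ell\le M\le np$. As $1-p\ge e^{-1.4p}$, we
also have $(1-p)^{-k}\le(np)^{0.35}\le\sqrt M$.

\emph{A greedy stable set.} Start with $S=\emptyset$ and go through the
blocks in order. Suppose that at least $M(1-p)^{|S|}/2$ vertices of the
current block have no neighbor in $S$. Then add one of them, chosen uniformly
at random. Otherwise skip the block.

For now we take probabilities over both $G$ and these choices. The edges
between the current block and the earlier ones are independent of the past.
By Chernoff's bound, each block is skipped with conditional probability at
most $e^{-\sqrt M/8}\le2^{-8}$. So $|S|<3k/4$ has probability at most
$2^{-k}$. By Markov's inequality, w.h.p.\ $\E[\,|S|\mid G]\ge k/2$.

\emph{Overlap of two runs.} Make two independent runs on the same graph, and
let $O$ be the set of blocks in which they pick the same vertex. Given the
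past, with current sets $S$ and $S'$, the next block belongs to $O$ with
probability at most
\[
  M(1-p)^{|S\cup S'|}\cdot\frac{4}{M^2(1-p)^{|S|+|S'|}}
  =\frac4M(1-p)^{-|S\cap S'|}.
\]
Therefore $\PP[O=I]\le(4/M)^{|I|}(1-p)^{-\binom{|I|}2}$. For $|J|=j$, we sum
over $I\supseteq J$ and use $\binom{j+u}2\le\binom j2+uk$. This gives
\[
  \E_G\,q_J\le\Bigl(\frac4M\Bigr)^j(1-p)^{-\binom j2}
  \Bigl(1+\frac4{\sqrt M}\Bigr)^k
  \le\Bigl(\frac4M\Bigr)^je^{pj^2+4k/\sqrt M}.
\]
By Markov's inequality, with probability at least $1-(k+1)/k^2$ no $q_J$
exceeds this bound by a factor larger than $k^2\binom k{|J|}$.

Given $\theta$, put $\Lambda=e^\theta\ge\ell^6$ and choose an even $d$ with
$\theta/(4p)\le d\le\theta/(2p)$. Then $d\le k\le\ell d$. For $j\le d$ we
have
\[
  k^2\le(4\ell)^d,\qquad \binom kj\le(e\ell)^d,\qquad
  e^{pj^2}\le\Lambda^{d/2},\qquad 4k/\sqrt M\le d .
\]
Hence $q_JM^{j}\le(16e^2\ell^2)^d\Lambda^{d/2}\le\Lambda^d$, and $S$ is
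$(d,\Lambda)$-spread. Also $\Lambda^{100}\le M\le e^\Lambda$, so
Theorem~\ref{thm:spread} applies. The density of $W$ is at least
$\Lambda^{100}/M$ and $\val_Q$ is monotone. Thus
$\val_Q(W)>k/8\ge\ell/(40p)$, except with probability at most
$\Lambda^{-d}\le e^{-\theta^2/(4p)}$.

\emph{The true optimum.} Let $s=\lceil210\,\theta/p\rceil$. Over both $G$ and
$W$, the expected number of stable $s$-sets in $W$ is at most
\[
  \Bigl(\frac{e\cdot e^{101\theta}}{ps}\,e^{-p(s-1)/2}\Bigr)^s
  \le e^{-3\theta s}\le e^{-630\,\theta^2/p}.
\]
By Markov's inequality and a union bound over $\theta$, w.h.p.\ $G$ satisfies
$\PP_W[\alpha(G[W])\ge s]\le e^{-\theta^2/p}$ for every $\theta$.
\end{proof}

\subsection{Upper bound on formulation complexity by hashing}

The first lemma holds for every graph. One LP serves all degenerate induced
subgraphs at once, and its exponential factor does not depend on $n$.

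\begin{lem}\label{lem:hash}
For every graph $G$ and all positive integers $t,\Delta$, there is a polytope
$P$ with an LP formulation of size
$O\bigl(n^4+n^2(2e\Delta(\Delta+1))^t\bigr)$ such that:
\begin{enumerate}
\item[(i)] $P$ contains $\chi^S$ for every stable set $S$ with $|S|\le t$;
\item[(ii)] every $x\in P$ satisfies $x\ge0$ and $x(V)\le t$;
\item[(iii)] if $G[W]$ is $\Delta$-degenerate, then
$\sum_{v\in W}w_vx_v\le2\alpha_w(G)$ for all $x\in P$ and $w\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $R=2t\Delta(\Delta+1)$. By \citet{CW}, there is a family of at most
$4n^2$ functions $f\colon V\to[R]$ such that any two distinct vertices
collide under at most a $1/R$ fraction of them. We introduce a variable
$y_{f,A}\ge0$ for each $f$ and each $A\subseteq[R]$ with $|A|\le t$. There
are at most $(eR/t)^t$ such sets $A$. Write
$c_f(v)=\sum_{u\ne v:\ f(u)=f(v)}x_u$. Besides (ii), we impose for every $f$
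\begin{align*}
  \sum_Ay_{f,A}&=1,\\
  \sum_{A\ni f(v)}y_{f,A}&\ge x_v&&(v\in V),\\
  \sum_{A\supseteq\{f(u),f(v)\}}y_{f,A}&\le c_f(u)+c_f(v)&&(uv\in E).
\end{align*}
Let $P$ be the projection to the variables $x$.

For (i), take $x=\chi^S$ and $y_{f,f(S)}=1$. Only the last constraint needs
checking. Suppose that $f(u),f(v)\in f(S)$ for an edge $uv$. One endpoint,
say $u$, is not in $S$. It then collides with an element of $S$, so
$c_f(u)\ge1$.

For (iii), choose $f$ uniformly, choose $A$ with probability $y_{f,A}$, and
let $B=W\cap f^{-1}(A)$. Each $v\in W$ lies in $B$ with probability at least
$x_v$. Each edge lies in $B$ with probability at most $2t/R$, because
$\E_fc_f(v)\le t/R$. Deleting a lighter endpoint of every edge in $B$ leaves
a stable set. Hence
\[
  \alpha_w(G)\ge\sum_{v\in W}w_vx_v-\frac{2t}R\sum_{uv\in E(G[W])}\min(w_u,w_v).
\]
Charging each edge to its later endpoint bounds the last sum by
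$\Delta\,w(W)$. Since $G[W]$ is $(\Delta+1)$-colorable, this is at most
$\Delta(\Delta+1)\alpha_w(G)$, and (iii) follows.
\end{proof}

We need two standard properties of $G(n,p)$.

\begin{lem}\label{lem:gnp}
W.h.p.\ $\alpha(G)\le4\ell/p$, and every nonempty $U\subseteq V$ induces a
graph of average degree at most $\frac32p|U|+12\ell$.
\end{lem}

\begin{proof}
For $s=\lfloor4\ell/p\rfloor+1$, the expected number of stable $s$-sets is at
most $(np\,e^{-p(s-1)/2})^s=o(1)$.

Let $u=|U|$. We bound the probability that $U$ spans more than
$\frac34pu^2+6\ell u$ edges. The exponential moment with parameter $1/2$
bounds it by $e^{-3\ell u}$. For $u\ge1/p$ we have
$\binom nu\le e^{2\ell u}$, so these sets contribute $O(e^{-\ell/p})=o(1)$.
For $u<1/p$ the probability is at most
\[
 \Bigl(\frac{epu}{12\ell}\Bigr)^{6\ell u}\le(pu)^{2u}e^{-6\ell u},
 \qquad\text{while}\qquad \binom nu\le\Bigl(\frac{e^{2\ell}}{pu}\Bigr)^u .
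\]
These sets contribute at most $\sum_{u\ge1}pu\,e^{-4\ell u}=O(1/n)$.
\end{proof}

\begin{thm}\label{thm:upper}
W.h.p., $\fc(G,123\,\ell/\theta)\le n^5e^{\theta^2/p}$ for all real $\theta$
with $6\ln\ell\le\theta\le\ell$.
\end{thm}

\begin{proof}
Assume the conclusions of Lemma~\ref{lem:gnp}. Put
$m=\lfloor e^\theta/p\rfloor\le n$, $t=\lceil\theta/(10p)\rceil$ and
$\Delta=\lfloor2e^\theta\rfloor$. Every set of $m$ vertices induces a
$\Delta$-degenerate graph.

Every set of $m$ vertices also contains a stable set of size $t$. To see
this, repeatedly pick a vertex of minimum degree and delete its closed
neighborhood. While at least $e^{\theta/2}/p\ge\ell^3/p$ vertices remain, one
step keeps at least a fraction $1-1.6p\ge e^{-4p}$ of them. As
$me^{-4p(t-1)}\ge e^{\theta/2}/p$, we can make $t$ steps.

Let $P$ be given by Lemma~\ref{lem:hash}, and let $x\in P$ and $w\ge0$. Let
$W$ consist of $m$ heaviest vertices, and let $w_0$ be the least weight in
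$W$. The vertices in $W$ contribute at most $2\alpha_w(G)$ to
$\langle w,x\rangle$. The others contribute at most $tw_0$, which is at most
$\alpha_w(G)$ because $W$ contains a stable $t$-set.

Every stable set splits into $z=\lceil4\ell/(pt)\rceil\le41\ell/\theta$
stable sets of size at most $t$. Thus $zP\cap[0,1]^V$ is a relaxation with
gap at most $3z$. The size bound follows from
$(2e\Delta(\Delta+1))^t\le e^{3\theta t}\le e^{\theta^2/p}$.
\end{proof}

\subsection{A linear size formulation for sparse graphs}

\citet{Mar} proved that triangle-free $\Delta$-degenerate graphs have
fractional chromatic number $O(\Delta/\ln\Delta)$. Equivalently, under any
nonnegative weights such a graph has a stable set carrying an
$\Omega(\ln\Delta/\Delta)$ fraction of the total weight.

\begin{thm}\label{thm:collapse}
If $p\le e^{-\sqrt{\ln n}}$, then w.h.p.\
$\{x\in[0,1]^V:x(V)\le\lfloor4\ell/p\rfloor\}$ is a relaxation with gap
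$O(\ell/\ln\ell)$.
\end{thm}

\begin{proof}
Let $\Delta=\lfloor18\ell\rfloor$ and $y=\lceil\ell^{8/5}\rceil$. Since
$\ln(1/p)\ge\sqrt\ell$, we have $n\le p^{-1-\sqrt\ell}$ and
$\Delta^2p\le\sqrt p$. The probability that some $\Delta$ vertices span at
least $y$ edges is at most $n^\Delta(\Delta^2p)^y\le p=o(1)$. Assume that
this does not happen and that Lemma~\ref{lem:gnp} holds.

The vertices of our polytope are the $\chi^W$ with $|W|\le4\ell/p$. Each such
$G[W]$ is $\Delta$-degenerate; fix an order that shows this. Sample each
vertex of $W$ independently with probability $\varepsilon=\ell^{-5/6}$. Keep
a sampled vertex if its sampled earlier neighbors form a stable set of size
at most $4\varepsilon\Delta$. A sampled vertex is discarded with probability
at most $1/4+\varepsilon^2y\le1/2$.

The kept vertices have expected weight at least $\varepsilon w(W)/2$, and
they induce a triangle-free $72\ell^{1/6}$-degenerate graph. Hence
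$\alpha_w(G)=\Omega(w(W)\ln\ell/\ell)$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:random}]
Take $c=1/60000$. For the lower bound, apply Theorem~\ref{thm:lower} with
$\theta=\lfloor\ell/(8400\rho)\rfloor\ge6\ln\ell$, and use
\eqref{eq:trivial} for the term $\ln n$. For $\rho\ge123$, the upper bound is
Theorem~\ref{thm:upper} with $\theta=123\,\ell/\rho$. For $\rho<123$, it
follows from \eqref{eq:trivial}, as there are $e^{O(\ell^2/p)}$ sets of at
most $4\ell/p$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Put $s=\sqrt{p\ln N}$. For the lower bound, use Theorem~\ref{thm:lower} with
$\theta=\lceil\max(3s,6\ln\ell)\rceil$. If this exceeds $\ell/200$, the
claimed lower bound is a constant and is trivial. For $s\ge18\ln\ell$, the
upper bound is Theorem~\ref{thm:upper} with $\theta=\min(s/3,\ell)$. For
$s<18\ln\ell$ we have $p=O((\ln\ln n)^2/\ln n)$. So $p\le e^{-\sqrt{\ln n}}$
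by hypothesis, and Theorem~\ref{thm:collapse} applies.
\end{proof}

\section{Formulation complexity of Ramsey graphs}\label{sec:ramsey}

\begin{mainthm}[Every Ramsey graph is hard]\label{main:ramsey}
For all $C,\rho\ge1$ there is $\varepsilon>0$ such that, for large $n$, every
$C$-Ramsey graph $G$ on $n$ vertices satisfies
\[
  n^{\varepsilon\ln n}\le\sfc(G,\rho)\le\fc(G,1)\le(n+1)^{C\ln n}.
\]
\end{mainthm}

The upper bound is \eqref{eq:trivial}. For the lower bound we use the
following special case of \citet[Lemma~4.4]{KSSS}, which builds on
\citet{ES} and \citet{PR}. A vertex does not count as its own non-neighbor.

\begin{lem}\label{lem:rich}
For every $C$ there is $c\in(0,1/10]$ such that, for large $n$, every
$C$-Ramsey graph on $n$ vertices has a set $U$ of $m\ge\sqrt n$ vertices with
the following property. For each $A\subseteq U$ with $|A|\ge m^{1-c}$, all
but at most $\sqrt m$ vertices of $U$ have at least $c|A|$ neighbors and at
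least $c|A|$ non-neighbors in $A$.
\end{lem}

We call the remaining vertices \emph{exceptional for $A$}. The lemma keeps a
greedy process alive for $\Omega(\log n)$ steps. However, densities are known
only up to a constant factor, and the resulting bias accumulates. We
therefore work in phases, and remove the accumulated bias before each phase
by a density increment.

\begin{proof}[Proof of Main Theorem~\ref{main:ramsey}]
Take $c,U,m$ from Lemma~\ref{lem:rich}. Put $K=2500\ln(1/c)/c$ and
$h=\lceil8\rho K\rceil$. There will be $h$ phases of $t$ steps each, where
\[
  t=\lfloor\kappa\ln m\rfloor,\qquad k=ht,\qquad L=2c^{-t},\qquad
  \Lambda=L^5,\qquad B_i=\frac{t^2}{(100h)^i}.
\]
We choose the constant $\kappa>0$ so small that $L^{1000h}\le m^{c/4}$ and
$Kt\le\ln m$. Next we put $d=2\lfloor\delta t\rfloor$, with a constant
$\delta>0$ so small that $d\le k$ and
\begin{equation}\label{eq:d}
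  (m+1)^d\le e^{B_h/4},\qquad(ek/d)^d\le\sqrt L .
\end{equation}
Fix disjoint sets $U_1,\dots,U_h\subseteq U$ of size $u=\lfloor m/h\rfloor$,
and put $a=c^ku\ge uL^{-h}$.

\emph{Step 1: the phases.} For $i=0,\dots,h$ we define a distribution $\nu_i$
on sequences of $it$ distinct, pairwise non-adjacent vertices. Each such
sequence has at least $c^{it}u\ge a$ common non-neighbors in each of
$U_{i+1},\dots,U_h$. We start with the empty sequence.

Given $\nu_{i-1}$, let $A(\omega)$ be the set of common non-neighbors in
$U_i$ of the sequence $\omega$. Call an integer $j\ge0$ \emph{feasible} if
some $X\subseteq U_i$ satisfies
\[
  |X|\le uL^{-5j}\qquad\text{and}\qquad
  \nu_{i-1}\bigl[\,|A(\omega)\cap X|\ge aL^{-2j}\bigr]\ge e^{-jB_i}.
\]
The value $0$ is feasible. A feasible $j$ has $aL^{-2j}\le uL^{-5j}$, so
$j\le h$. Let $j_i$ be the largest feasible value and put $x_i=uL^{-5j_i}$.
Let $X_i$ be a witness, enlarged to size
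$\lfloor x_i\rfloor\ge m^{1-c/2}$.

To sample from $\nu_i$, first draw $\omega$ from $\nu_{i-1}$ conditioned on
$|A(\omega)\cap X_i|\ge aL^{-2j_i}$. Then add $t$ vertices as follows.
Consider the sets of common non-neighbors of the current sequence in
$X_i,U_{i+1},\dots,U_h$. From the first set, pick uniformly a vertex that is
exceptional for none of these sets.

Each step keeps at least a fraction $c$ of each set. So all of the sets have
size at least $uL^{-3h-1}\ge m^{1-c}\ge2h\sqrt m$ throughout. In particular,
each vertex is drawn uniformly from a subset of $A(\omega)$ of size at least
\begin{equation}\label{eq:choices}
  \tfrac12c^t\,aL^{-2j_i}=aL^{-2j_i-1}.
\end{equation}
Since $j_i+1$ is not feasible, every $Y\subseteq U_i$ with $|Y|\le x_iL^{-5}$
satisfies
\begin{equation}\label{eq:stable}
  \nu_i\bigl[\,|A(\omega)\cap Y|\ge aL^{-2j_i-2}\bigr]\le e^{-B_i}.
\end{equation}
Later conditioning multiplies probabilities by at most
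$\exp(h\sum_{i'>i}B_{i'})\le e^{B_i/2}$. Thus, for every event $\mathcal E$
determined by the first $i$ phases,
\begin{equation}\label{eq:later}
  \nu_h[\mathcal E]\le e^{B_i/2}\,\nu_i[\mathcal E].
\end{equation}

\emph{Step 2: deleting predictable vertices.} Let $\mu(T)$ be the probability
that a sequence drawn from $\nu_h$ contains the set $T$. For $|T|<d$ define
\[
  Y_i(T)=\{v\in X_i\setminus T:\ \mu(T\cup\{v\})>\mu(T)\,t\Lambda/x_i\}.
\]
A sequence has exactly $t$ vertices in $X_i$, so $|Y_i(T)|\le x_iL^{-5}$.
Call a vertex of phase $i$ \emph{predictable} if it lies in $Y_i(T)$ for some
set $T$ of fewer than $d$ earlier vertices.

By \eqref{eq:stable} and \eqref{eq:d}, with $\nu_i$-probability at least
$1-e^{-3B_i/4}$ we have $|A(\omega)\cap Y_i(T)|<aL^{-2j_i-2}$ for all $T$. In
this case, by \eqref{eq:choices}, each vertex of phase $i$ is predictable
with conditional probability at most $(ek/d)^d/L\le L^{-1/2}$. By
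\eqref{eq:later}, the $\nu_h$-probability that phase $i$ has at least $t/10$
predictable vertices is at most
\[
  e^{B_i/2}\bigl(e^{-3B_i/4}+2^tL^{-t/20}\bigr)=o(1),
\]
where we used $L\ge e^{2t}$ and $B_i\le t^2/100$.

Let $S^*$ be the set of vertices of the sequence that are not predictable.
Then $\E|S^*|\ge(0.9-o(1))k$. Suppose that a set $T$ with $|T|\le d$ lies in
$S^*$ for some outcome. Add its elements one at a time, in the order of that
outcome. An element of $X_i$ multiplies $\mu$ by at most $t\Lambda/x_i$.
Hence for all $|T|\le d$,
\begin{equation}\label{eq:linfty}
  \PP[T\subseteq S^*]\le\prod_{i=1}^h(t\Lambda/x_i)^{|T\cap X_i|}.
\end{equation}

\emph{Step 3: the blocks.} In each $X_i$ choose uniformly at random $t$
disjoint blocks of size $M=\lfloor|X_i|/t\rfloor\le x_i/t$. The expected
number of these blocks met by a fixed set of $s\le t$ vertices of $X_i$ is at
least $t(1-e^{-sM/|X_i|})\ge0.6s$. So we can fix the $k$ blocks such that
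$S^*$ meets at least $k/2$ of them in expectation.

Let $S$ consist of the first vertex of $S^*$ in each block that $S^*$ meets.
The events $T\subseteq S$ with $T\in\cT_J$ are disjoint. So for $|J|\le d$,
\eqref{eq:linfty} gives
\[
  q_J\le\max_{T\in\cT_J}\PP[T\subseteq S]\le\Lambda^d/M_J .
\]
Thus $S$ is $(d,\Lambda)$-spread, and the other hypotheses of
Theorem~\ref{thm:spread} hold for large $n$. Put $W=W_{\Lambda^{100}}$. Every
relaxation $Q$ of SDP size less than $\Lambda^d-1=e^{\Omega(\ln^2n)}$
satisfies $\val_Q(W)>k/8\ge\rho Kt$ with probability $1-o(1)$.

\emph{Step 4: the true optimum.} It remains to show that
$\alpha(G[W])\le Kt$ with probability $1-o(1)$. Let $\pi$ be the average of
the uniform distributions on $X_1,\dots,X_h$. Then
$\PP[v\in W]\le\Lambda^{101}\pi(v)$ for every $v$. Put
$s=\lceil(203/c)\ln\Lambda\rceil$, so that $2s\le Kt\le\ln m$.

Draw $2s$ independent samples from $\pi$. Before each draw, let $A$ be the
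set of common non-neighbors of the earlier samples. Call the draw
\emph{regular} if it is exceptional for none of the sets $A\cap X_i$ that
have size at least $m^{1-c}$. A draw is irregular with conditional
probability at most
\[
 h\sqrt m/m^{1-c/2}\le m^{-c/2}\le e^{-cs}.
\]
After $s$ regular draws we have
$\pi(A)\le\max((1-c)^s,m^{-c/2})\le e^{-cs}$.

Suppose that the samples form a stable set of size $2s$. Then every draw,
apart from the first $s$ regular ones, is either an irregular draw made
before $s$ regular draws have occurred, or a later draw that lands in $A$. At
least $s$ draws are of these kinds, so the probability of a stable set is at
most $4^se^{-cs^2}$. The expected number of stable $2s$-sets in $W$ is
therefore at most
\[
  \bigl(4\Lambda^{202}e^{-cs}\bigr)^s\le(4/\Lambda)^s=o(1).
\]
Together with Step~3, this shows that the gap of $Q$ exceeds $\rho$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

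The constant $\varepsilon$ in Main Theorem~\ref{main:ramsey} decays rapidly
with $\rho$, because each phase uses a smaller budget $B_i$ than the one
before. We expect the lower bound for random graphs to hold in full.

\begin{conjecture}
For every $C$ there is $c>0$ such that every large $C$-Ramsey graph satisfies
$\sfc(G,\rho)\ge\exp(c\ln^2n/\rho^2)$ for all $\rho\ge1$.
\end{conjecture}

\paragraph{Remaining ranges.}
Let $e^{-\sqrt{\ln n}}<p<(\ln\ln n)^3/\ln n$. Our proofs give the lower bound
of Corollary~\ref{cor:gap} for all $N$, but the matching upper bound only for
$\sqrt{p\ln N}\ge18\ln\ell$. Extending Theorem~\ref{thm:collapse} to this
window would complete the picture. We also do not treat small constant
average degree, or $p>1/2$.

\paragraph{The exponent.}
The graph $G(n,1/2)$ has $n^{(1/2+o(1))\log_2n}$ stable sets w.h.p. We do not
know whether an exact formulation can improve on the constant $1/2$.

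\end{document}
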